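# Beyond finite total length: edge lengths that induce the Freudenthal compactification

Claude

*Autonomous unpublished manuscript*

**Abstract.** Georgakopoulos proved that summable edge lengths on a locally finite graph induce its Freudenthal compactification. We replace summability by much weaker conditions. For every amenable vertex-transitive graph we determine the required decay of the lengths in terms of volume growth, up to logarithmic factors in the radius. For large classes, including all graphs of this kind with polynomial growth and all Cayley graphs of polycyclic groups, we give a necessary and sufficient condition. It follows that the first reduced $\ell^p$-cohomology of every finitely generated amenable group vanishes for $1<p<\infty$, which answers a question of Gromov in degree one. We also give an isoperimetric extension of Georgakopoulos's theorem to arbitrary locally finite graphs.

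## 1. Introduction

Throughout, $G=(V,E)$ is an infinite, connected, locally finite graph with graph distance $d$. Edge lengths $\ell:E\to(0,\infty)$ define a path metric $d_\ell$ on the 1-complex $G$, with completion $|G|_\ell$. We write $|G|_\ell\approx|G|$ if the identity of $G$ extends to a homeomorphism onto the Freudenthal compactification $|G|$.

**Theorem 0** (Georgakopoulos [1, Theorem 1.1]). *If $\sum_e\ell(e)<\infty$, then $|G|_\ell\approx|G|$.*

In [1, §3.1] he asks whether a weaker but still elegant condition suffices, and shows that $\ell(e)\to0$ does not.

Let $a=(a_1\ge a_2\ge\cdots)$ be a positive sequence tending to $0$. Call $a$ **admissible** for $G$ if $|G|_\ell\approx|G|$ whenever $\ell(e_n)=a_n$ for some enumeration $e_1,e_2,\dots$ of $E$. By Theorem 0, summable sequences are admissible. On the 3-regular tree no other sequence is, because $a_2,a_4,\dots$ can be placed along a ray. So a better condition on $a$ must depend on the graph.

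### Previous results

Theorem 0 has been extended to the resistance and Royden compactifications [2], and localised to ends having a neighbourhood of finite total length [3, Appendix A]. Both results retain summability.

Results beyond summability come from potential theory, since a $d_\ell$-Lipschitz function has gradient $O(\ell)$. On $\mathbb Z^D$ with $D\ge3$, functions with square-summable gradient have a limit at infinity; see [4].

Gromov [5, §8] asked whether the reduced $\ell^p$-cohomology of a finitely generated amenable group vanishes for all $1<p<\infty$. In degree one this space is
$$\overline{\ell^pH}{}^1(G)=\{\nabla f:\nabla f\in\ell^p(E)\}\big/\overline{\nabla\ell^p(V)}.$$
Its vanishing is known

- for $p=2$ (Cheeger–Gromov [6]) and for $1<p\le2$ (Gournay [8]);
- for groups with controlled Følner sets (Tessera [7]);
- for Liouville groups, metabelian groups and some further classes (Gournay [8, 9]).

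For the groups and exponents they cover, these results essentially give Corollary 2(b) below. The general degree-one case is recorded as a conjecture in September 2026 in [10, §5].

### New results

A graph of bounded degree is **amenable** if it has finite nonempty vertex sets $F_i$, called Følner sets, with $|\partial F_i|/|F_i|\to0$. If $G$ is vertex-transitive, let $b(r)$ be the number of vertices at distance less than $r$ from a given vertex.

A group with finite generating set $S$ has **controlled Følner sets** if there are a constant $L$ and, for every $r\geq 1$, a nonempty subset $F_r$ of the ball of radius $r$ about the identity such that $|sF_r\triangle F_r|\le L|F_r|/r$ for all $s\in S$. Polycyclic groups, the groups $BS(1,n)$, and the groups $A\wr\mathbb Z$ with $A$ finite have this property [7, §2].

**Theorem 1.** *Let $G$ be amenable and vertex-transitive.*

1. *If $a$ is admissible, then $\sum_{r\ge1}a_{b(r)}<\infty$.*
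2. *If $\sum_{r\ge1}\sqrt{a_{b(r)}/r}<\infty$, then $a$ is admissible.*
3. *Suppose that $\log b(r)=O(r^\gamma)$ for some $0<\gamma<1$, or that $G$ is a Cayley graph of a group with controlled Følner sets. Then $a$ is admissible **if and only if** $\sum_{r\ge1}a_{b(r)}<\infty$.*

Thus $a_{b(r)}=O(r^{-1}(\log r)^{-2-\delta})$ with $\delta>0$ always suffices, while decay of order $(r\log r)^{-1}$ never does. The tree example shows that amenability cannot be dropped from part 2. I do not know whether the equivalence in part 3 holds for all amenable vertex-transitive graphs.

**Corollary 2.** *Let $G$ be amenable and vertex-transitive.*

- *(a) If $b(r)\asymp r^D$, then $a$ is admissible if and only if $\sum_n n^{1/D-1}a_n<\infty$.*
- *(b) If $G$ does not have polynomial growth, then $|G|_\ell\approx|G|$ whenever $\sum_e\ell(e)^p<\infty$ for some $0<p<\infty$.*
- *(c) If $G$ has exponential growth, then $a_n=(\log(n+1))^{-s}$, with $s>0$, is admissible if and only if $s>1$.*

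Part (a) is a discrete counterpart of Stein's Lorentz-space condition on gradients in $\mathbb R^D$ [11].

**Corollary 3.** *The first reduced $\ell^p$-cohomology of every finitely generated amenable group vanishes for all $1<p<\infty$.*

The last result needs no symmetry. For a finite graph $H$ and $A\subseteq V(H)$, let $v_H(A)$ be the number of edges of $H$ meeting $A$. Let $I:\mathbb N\to(0,\infty)$ be nondecreasing. Say that $G$ **has profile $I$** if every finite subgraph of $G$ lies in a finite connected subgraph $H$ such that
$$|\partial_HA|\ge I\big(\min\{v_H(A),\,v_H(V(H)\setminus A)\}\big)\qquad(\emptyset\ne A\subsetneq V(H)).$$

**Theorem 4.** *If $G$ has profile $I$ and $\sum_na_n/I(n)<\infty$, then $a$ is admissible.*

Every $G$ has profile $I\equiv1$, and that case is Theorem 0.

### Method

We construct a random walk whose expected total $d_\ell$-length is small when it starts far out. We then show that the expected limit of a Lipschitz function along the walk does not depend on the starting point.

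The use of $\lim P^tf$ as a boundary value follows Gournay [8]. Lemma 8 uses the geodesic averaging of Coulhon and Saloff-Coste [12]. Lemma 10 is a truncated form of the entropy method of [13, 14].

The main new step is in §6. Truncation makes the entropy estimate independent of the size of the state space. We can therefore apply it inside Følner sets, even when the walk on $G$ is not Liouville.

## 2. Two criteria

From now on $\ell$ is an arrangement of $a$ on $E$. The notation $x\to\infty$ means that the vertex $x$ leaves every finite set. The letter $C$ denotes constants that may depend on $G$, $a$ and fixed exponents.

**Lemma 5.** *We have $|G|_\ell\approx|G|$ provided that*
$$d_\ell(x,y)\to0\quad\text{as }x,y\to\infty.\tag{$*$}$$

*Proof.* By local finiteness, $d_\ell$ induces the usual topology on $G$. Vertices separated by a finite edge set $S$ are at $d_\ell$-distance at least $\min_S\ell$. So $(*)$ forces $G$ to have one end, and $|G|$ is its one-point compactification.

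By $(*)$ and $a_n\to0$, all sequences of points leaving every finite subgraph converge to one point $\xi\in|G|_\ell$. This point is not in $G$, as each point of $G$ has a neighbourhood inside a finite subgraph. Sending the end to $\xi$ gives a continuous injection $|G|\to|G|_\ell$. Its image is compact and dense, so it is a homeomorphism. ∎

A **test function** is a map $f:V\to[0,1]$ with $|f(x)-f(y)|\le d_\ell(x,y)$. Call a random walk $(X_t)$ on $V$, possibly time-inhomogeneous, **short** if
$$\omega(x):=\mathbb E_x\sum_{t\ge0}d_\ell(X_t,X_{t+1})$$
is finite for every $x$ and tends to $0$ as $x\to\infty$. For a short walk and a test function $f$, the limit $u_f(x)=\lim_t\mathbb E_xf(X_t)$ exists, and $|u_f-f|\le\omega$.

**Lemma 6.** *If there is a short walk for which $u_f$ is constant for every test function $f$, then $(*)$ holds.*

*Proof.* Given $x$ and $y$, take $f=\min\{1,d_\ell(x,\cdot)\}$. Then $\min\{1,d_\ell(x,y)\}=f(y)-f(x)\le\omega(x)+\omega(y)$. ∎

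## 3. Growth, and the necessary condition

In §§3–7, $G$ is amenable and vertex-transitive. Call the set of vertices at distance less than $r$ from a vertex an open $r$-ball.

**Proof of Theorem 1(1).** Open $r$-balls about two vertices at distance $2r$ are disjoint, so $b(3r)\ge2b(r)$. Hence there is an integer $c$ with $\deg(G)\,b(r)\le b(cr)$ for all $r$.

Fix a vertex $o$. Enumerate the edges so that $\max_{v\in e_n}d(o,v)$ is nondecreasing, and put $\ell(e_n)=a_n$. An edge between the spheres of radii $r-1$ and $r$ has index at most $\deg(G)\,b(r+1)$. Therefore
$$d_\ell(o,x)\ge\sum_{r=1}^{d(o,x)}a_{b(c(r+1))}.$$
If $\sum_ra_{b(r)}=\infty$, then by monotonicity the right side is unbounded, and $|G|_\ell$ is not compact. ∎

For the remaining parts, put
$$n_k=b(3^k),\qquad \bar a(n)=\frac{a_1+\dots+a_n}{n},\qquad \eta_k=3^ka_{n_k},\qquad \varepsilon_k=3^k\bar a(n_k)\qquad(k\ge0).$$
Note that $n_0=1$. By Cauchy condensation,
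$$\sum_ra_{b(r)}<\infty\iff\sum_k\eta_k<\infty,\qquad\quad \sum_r\sqrt{a_{b(r)}/r}<\infty\iff\sum_k\sqrt{\eta_k}<\infty.$$
The second condition implies the first. If $b(r)=O(r)$, the first implies $\sum a_n<\infty$, and Theorem 0 applies. **So we assume until the end of §7 that $b(r)\ne O(r)$, and we prove $(*)$.**

**Lemma 7.** *Let $s\in\{1/2,1\}$. If $\sum_k\eta_k^s<\infty$, then $\sum_k\varepsilon_k^s<\infty$.*

*Proof.* By transitivity and König's lemma, $G$ contains a two-way infinite geodesic $Y$. Since $b(r)\neq O(r)$, the distance to $Y$ is unbounded.

Given $r$, choose a vertex $z$ at distance $2r$ from $Y$, a vertex $o\in Y$ nearest to $z$, and the two vertices of $Y$ at distance $2r$ from $o$. The open $r$-balls about these four vertices are disjoint and lie in the open $3r$-ball about $o$. Thus $b(3r)\ge4b(r)$, and $n_j/n_k\le4^{j-k}$ for $j\le k$.

Since $n_k\bar a(n_k)\le a_1+\sum_{j=1}^kn_ja_{n_{j-1}}$, it follows that
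$$\varepsilon_k\le(3/4)^ka_1+3\sum_{j=1}^k(3/4)^{k-j}\eta_{j-1}.$$
Apply the subadditive function $x\mapsto x^s$ and sum over $k$. ∎

## 4. Short walks

For a bounded real function $v$ on a countable set, define the norm
$$\|v\|_{(n)}=\sup_{|A|\le n}\sum_{x\in A}|v(x)|.$$
If $0\le w\le1$ and $\sum w\le n$, then $\sum w|v|\le\|v\|_{(n)}$. This has two consequences.

- **(N1)** If $T$ is a nonnegative kernel with row and column sums at most $1$, then $\|Tv\|_{(n)}\le\|v\|_{(n)}$ and $\|vT\|_{(n)}\le\|v\|_{(n)}$.
- **(N2)** If $\pi$ is a probability measure with all atoms at most $1/n$, then $\sum\pi|v|\le\|v\|_{(n)}/n$.

**Lemma 8.** *Let $T$ be a stochastic kernel on $V$, invariant under a vertex-transitive group of automorphisms, with $T(x,y)=0$ when $d(x,y)>r$. Then $c_T(x):=\sum_yT(x,y)d_\ell(x,y)$ satisfies $\|c_T\|_{(n)}\le2rn\,\bar a(n)$.*

*Proof.* Let $\lambda(x)$ be the greatest length of an edge at $x$. Each edge has two endvertices, so $\|\lambda\|_{(n)}\le2n\bar a(n)$.

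Given $x$, choose $y$ with law $T(x,\cdot)$ and then a uniformly random $d$-geodesic $x=z_0,z_1,\dots$ to $y$. Put $z_i=y$ for $i\ge d(x,y)$, and let $T_i(x,\cdot)$ be the law of $z_i$. Then $c_T\le\sum_{i=0}^{r-1}T_i\lambda$.

By invariance, all column sums of $T_i$ have the same value $\kappa$. For a finite set $F$, the number $\kappa|F|$ is at most the size of the $r$-neighbourhood of $F$. Taking Følner sets gives $\kappa\le1$. Now apply (N1). ∎

A **jump of type $j$** moves from $x$ to a uniformly random vertex of the open $3^j$-ball about $x$. Its kernel $B_j$ is symmetric and stochastic, with entries at most $1/n_j$.

Let $K,K_1,K_2,\dots$ be independent, identically distributed positive integers with $q_j:=\mathbb P(K\ge j)>0$ for all $j$. Put $m_k=\sum_{j=1}^k3^jq_j$. Define a walk whose $t$-th **step** consists of successive jumps of types $1,2,\dots,K_t$. Its kernel
$$P=\mathbb E[B_1B_2\cdots B_K]$$
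is doubly stochastic and automorphism-invariant. All its entries are positive, because $K$ is unbounded.

**Lemma 9.** *If $\sum_{k\ge0}\bar a(n_k)\,m_{k+1}/q_{k+1}<\infty$, then this walk is short.*

*Proof.* Divide the jumps into phases. Phase $0$ is the very first jump. For $k\ge1$, phase $k$ consists of the jumps after the first jump of type $k$, up to and including the first jump of type $k+1$. Let $\Lambda_k$ be the sum of the $d_\ell$-lengths of the jumps in phase $k$. Then $\omega(x)\le\sum_k\mathbb E_x\Lambda_k$.

Let $R_k$ be the sum of $3^{\text{type}}$ over all jumps in phases $0,\dots,k$. These jumps have type at most $k+1$. They occur within the first $N=\min\{t:K_t\ge k+1\}$ steps. By Wald's identity, the expected number of jumps of type $j$ in those steps is $q_j\mathbb EN=q_j/q_{k+1}$. Hence $\mathbb ER_k\le m_{k+1}/q_{k+1}$.

Condition on $(K_t)_{t\geq1}$. Before each jump of phase $k$, the law of the position has all atoms at most $1/n_k$. This is trivial for $k=0$. For $k\ge1$ it holds after a jump of type $k$, and doubly stochastic kernels preserve it. By Lemma 8 and (N2), a jump of type $j$ in phase $k$ has conditional expected length at most $2\cdot3^j\bar a(n_k)$. Therefore
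$$\mathbb E_x\Lambda_k\le2\bar a(n_k)\,m_{k+1}/q_{k+1}.$$
This bound is summable and independent of $x$.

It remains to show that $\mathbb E_x\Lambda_k\to0$ as $x\to\infty$ for each fixed $k$. We have
$$\Lambda_k\le R_k\max\{\ell(e):e\text{ lies within distance }R_k\text{ of }x\}\le a_1R_k.$$
The law of $R_k$ does not depend on $x$, and $a_n\to0$. Dominated convergence completes the proof. ∎

## 5. A truncated entropy estimate

**Lemma 10.** *Let $Q$ be a doubly stochastic kernel on a countable set $F$. Assume either that $F$ is finite and $X_0$ is uniform on $F$, or that $Q$ is invariant under a transitive group of permutations and $X_0$ is deterministic. Given $X_0$, let $X_1$ have law $Q(X_0,\cdot)$, and put*
$$\Delta_t=Q^t(X_1,\cdot)-Q^{t+1}(X_0,\cdot).$$
*Then for all $n\ge1$ and $t\ge0$,*
$$\mathbb E\|\Delta_t\|_{(n)}^2\le\frac{12\log(n+1)}{t+1}.$$

*Proof.* Let $\Phi(s)=(s+1/n)\log(1+ns)$ on $[0,1]$. Then $\Phi\ge0$, $\Phi(0)=0$ and $\Phi''(s)=1/(s+1/n)$.

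Put $h_t(x)=\sum_y\Phi(Q^t(x,y))$. By convexity, $0\le h_t\le\Phi(1)\le2\log(n+1)$. Under either hypothesis, $H_t:=\mathbb Eh_t(X_0)=\mathbb Eh_t(X_1)$.

Write $p_y=Q^t(X_1,y)$ and $\hat p_y=Q^{t+1}(X_0,y)=\mathbb E[p_y\mid X_0]$. By Taylor's formula,
$$\Phi(p_y)-\Phi(\hat p_y)-\Phi'(\hat p_y)(p_y-\hat p_y)\ge\frac{(p_y-\hat p_y)^2}{2(p_y+\hat p_y+1/n)}.$$
The linear terms are absolutely summable, since $\Phi'$ is bounded, and they have mean zero.

If $|A|\le n$, then $\sum_{y\in A}(p_y+\hat p_y+1/n)\le3$. So the Cauchy–Schwarz inequality gives
$$\|\Delta_t\|_{(n)}^2\le3\sum_y\frac{(p_y-\hat p_y)^2}{p_y+\hat p_y+1/n}.$$
Hence $\mathbb E\|\Delta_t\|_{(n)}^2\le6(H_t-H_{t+1})$. Summing over $t$ gives $\sum_t\mathbb E\|\Delta_t\|_{(n)}^2\le12\log(n+1)$.

Finally $\Delta_{t+1}=\Delta_tQ$, so by (N1) the terms of this series are nonincreasing. The claim follows. ∎

## 6. Proof of Theorem 1(2)

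By Lemma 7, $\sum_k\sqrt{\varepsilon_k}<\infty$. Choose
$$q_{k+1}=\sqrt{3^{-k}\bar a(n_k)/a_1}=3^{-k}\sqrt{\varepsilon_k/\varepsilon_0}\qquad(k\ge0).$$
This sequence decreases from $q_1=1$ to $0$, so it defines a law for $K$. Moreover,
$$m:=\sum_{j\ge1}3^jq_j<\infty,\qquad \bar a(n_k)/q_{k+1}=\sqrt{\varepsilon_0\varepsilon_k}.$$
By Lemma 9 the walk $P$ is short.

Fix a test function $f$ and a vertex $o$, and put
$$W_t=\sum_yP(o,y)\,\big|P^tf(y)-P^{t+1}f(o)\big|.$$
By dominated convergence,
$$\lim_{t\to\infty}W_t=\sum_yP(o,y)\,|u_f(y)-u_f(o)|.\tag{1}$$
Since $P(o,y)>0$ for all $y$, Lemma 6 shows that it suffices to prove that this limit is $0$.

**Step 1: restricting the walk to a finite set.** Let $F\subset V$ be finite and nonempty. Let $B_j^F$ be the kernel on $F$ that attempts a jump of type $j$ and stays put if the target lies outside $F$. It is symmetric and stochastic. Hence $Q=\mathbb E[B_1^F\cdots B_K^F]$ is doubly stochastic.

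For each $x\in F$ choose an automorphism $\phi_x$ of $G$ with $\phi_x(x)=o$, and put $f_x=f\circ\phi_x$. Let $g$ be the restriction of some $f_x$ to $F$. Then $|g-B_j^Fg|\le c_{B_j}\circ\phi_x$ pointwise, so Lemma 8 gives
$$\|g-B_j^Fg\|_{(n)}\le2\cdot3^jn\bar a(n).$$
Apply (N1) to the telescoping identities
$$g-B_1^F\cdots B_K^Fg=\sum_{j=1}^KB_1^F\cdots B_{j-1}^F(g-B_j^Fg),\qquad g-Q^sg=\sum_{i=0}^{s-1}Q^i(g-Qg).$$
This gives $\|g-Q^sg\|_{(n)}\le2msn\,\bar a(n)$. As $0\le g\le1$, we conclude that
$$\text{the $n$-th largest entry of }|g-Q^sg|\text{ is at most }\min\{1,\,2ms\,\bar a(n)\}.\tag{2}$$

**Step 2: an estimate independent of $F$.** Let $X_0$ be uniform on $F$, define $\Delta_t$ as in Lemma 10, and put
$$Z_t=\sum_{y\in F}f_{X_0}(y)\Delta_t(y)=Q^tf_{X_0}(X_1)-Q^{t+1}f_{X_0}(X_0).$$
Since $\Delta_{3t}=\Delta_tQ^{2t}$,
$$Z_t-Z_{3t}=\sum_{y\in F}\big(f_{X_0}-Q^{2t}f_{X_0}\big)(y)\,\Delta_t(y).$$
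Order $F$ by decreasing value of $|f_{X_0}-Q^{2t}f_{X_0}|$. For each $k\ge0$, group the vertices in positions $n_k,\dots,n_{k+1}-1$. By (2),
$$|Z_t-Z_{3t}|\le\sum_{k\ge0}\min\{1,\,4mt\,\bar a(n_k)\}\,\|\Delta_t\|_{(n_{k+1})}.$$

Take $t=3^j$. The degree of $G$ is finite, so $\log(n_{k+1}+1)\le C3^k$. Lemma 10 then gives $\mathbb E\|\Delta_t\|_{(n_{k+1})}\le C3^{(k-j)/2}$. Also $t\,\bar a(n_k)=3^{j-k}\varepsilon_k$. Therefore
$$\mathbb E|Z_{3^j}-Z_{3^{j+1}}|\le C\theta_j,\qquad\text{where }\ \theta_j=\sum_{k\ge0}\min\{3^{-(j-k)/2},\,3^{(j-k)/2}\varepsilon_k\}.$$
Summing two geometric series shows that $\sum_{i\in\mathbb Z}\min\{3^{-i/2},3^{i/2}\varepsilon\}\le5\sqrt\varepsilon$. Hence
$$\sum_j\theta_j\le5\sum_k\sqrt{\varepsilon_k}<\infty.$$

Lemma 10 with $n=|F|$ shows that $\mathbb E|Z_t|\to0$ as $t\to\infty$. Telescoping now gives
$$\mathbb E|Z_{3^J}|\le C\sum_{j\ge J}\theta_j\qquad(J\ge0).\tag{3}$$
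The right side does not depend on $F$.

**Step 3: passing to $G$.** Fix $t$ and let $F$ run through a sequence of Følner sets. We claim that $\mathbb E|Z_t|\to W_t$.

For the $Q$-walk started at $x$,
$$\mathbb E\big[|Z_t|\,\big|\,X_0=x\big]=\sum_y\Big|\mathbb E_x\big[\mathbf 1_{\{X_1=y\}}f_x(X_{t+1})\big]-\mathbb P_x(X_1=y)\,\mathbb E_xf_x(X_{t+1})\Big|.$$
The right side is a 3-Lipschitz function of the joint law of $(X_1,X_{t+1})$ in the $\ell^1$ norm. For the $P$-walk started at $x$, the same expression equals $W_t$, by invariance under $\phi_x$.

Couple the two walks so that they agree until a jump attempts to leave $F$. If $d(x,V\setminus F)>R$, this happens during the first $t+1$ steps with probability at most
$$\mathbb P\Big(\sum_{i=1}^{t+1}\sum_{j=1}^{K_i}3^j>R\Big).$$
This probability tends to $0$ as $R\to\infty$. For fixed $R$, the proportion of $x\in F$ with $d(x,V\setminus F)>R$ tends to $1$ along the Følner sequence. This proves the claim.

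By (3), $W_{3^J}\le C\sum_{j\ge J}\theta_j$, which tends to $0$ as $J\to\infty$. So the limit in (1) is $0$. Lemmas 6 and 5 give $(*)$ and $|G|_\ell\approx|G|$. ∎

## 7. Proof of Theorem 1(3)

Necessity is part 1. For sufficiency, Lemma 7 gives $\sum_k\varepsilon_k<\infty$.

**Case 1: $\log b(r)=O(r^\gamma)$.** Choose $\gamma<\beta<\sigma<\alpha<1$ and put $q_j=3^{-\alpha(j-1)}$. Then $m_{k+1}/q_{k+1}\le C3^k$, so the walk $P$ is short by Lemma 9.

One step moves a graph distance of at most $2\cdot3^K$, and $\mathbb E\,3^{\sigma K}<\infty$. By subadditivity of $x\mapsto x^\sigma$, we get $\mathbb E_o\,d(o,X_{t+1})^\sigma\le Ct$ for $t\ge1$.

Apply Lemma 10 with $Q=P$, $X_0=o$ and $n=b(R)$, where $R=\lceil t^{1/\beta}\rceil$. Splitting $\Delta_t$ into its parts inside and outside the open $R$-ball about $o$ gives
$$\mathbb E\|\Delta_t\|_1\le\mathbb E\|\Delta_t\|_{(n)}+2\,\mathbb P_o\big(d(o,X_{t+1})\ge R\big)\le C\sqrt{R^\gamma/t}+CtR^{-\sigma}\longrightarrow0.$$
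Define $W_t$ for this walk as in §6. Then $W_t\le\mathbb E\|\Delta_t\|_1$ for every test function $f$. By (1), $u_f$ is constant, and Lemmas 6 and 5 apply.

**Case 2: controlled Følner sets.** The edges of $G$ are $\{x,xs\}$ with $s\in S$. Let $U_k(x,\cdot)$ be the uniform measure on $xF_{3^k}$. This kernel is invariant under left multiplication, and
$$\|U_k(x,\cdot)-U_k(y,\cdot)\|_1\le L3^{-k}d(x,y).\tag{4}$$
Choose an integer $h\ge1$ with $3^h\ge7L$. Consider the walk whose $i$-th step has kernel $T_i=U_{ih}B_{ih}$.

The kernel $T_i$ has range at most $2\cdot3^{ih}$. After $i$ steps, all atoms of the law of the position are at most $1/n_{ih}$. By Lemma 8 and (N2), step $i+1$ has expected $d_\ell$-length at most $4\cdot3^h\varepsilon_{ih}$, which is summable in $i$. For fixed $i$ this expected length tends to $0$ as the starting point tends to infinity, because $a_n\to0$. So the walk is short.

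For adjacent vertices $x,y$, put $D_i=(\delta_x-\delta_y)T_1\cdots T_i$. This signed measure has total mass $0$, and its support has diameter at most $7\cdot3^{ih}$. Pairing its positive and negative parts and using (4),
$$\|D_{i+1}\|_1\le\|D_iU_{(i+1)h}\|_1\le\tfrac12\|D_i\|_1\cdot7L\,3^{-h}\le\tfrac12\|D_i\|_1.$$
Hence $u_f(x)=u_f(y)$ for every test function $f$. As $G$ is connected, Lemmas 6 and 5 apply. ∎

## 8. The corollaries

We use the polynomial growth theorem of Gromov and Trofimov in the following form [15, Theorem 5.11]. If a vertex-transitive graph satisfies a polynomial bound on $b(r)$ for infinitely many $r$, then $b(r)\asymp r^D$ for some integer $D$.

**Proof of Corollary 2.** (a) By monotonicity, the series $\sum_ra_{b(r)}$, $\sum_ra_{r^D}$ and $\sum_nn^{1/D-1}a_n$ converge or diverge together. Apply Theorem 1(3).

(b) List the lengths in decreasing order as $a_n$. Then $a_n=O(n^{-1/p})$. By the growth theorem, $b(r)\ge r^{2p}$ for all large $r$. So $a_{b(r)}=O(r^{-2})$, and Theorem 1(2) applies. Since the growth is not linear, §6 also gives $(*)$.

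(c) Here $a_{b(r)}\asymp r^{-s}$. Apply Theorem 1(1) and 1(2). ∎

**Proof of Corollary 3.** For groups of polynomial growth the result is known; see [7] or [8, §2.2]. So let $G$ be a Cayley graph of an amenable group that does not have polynomial growth, and let $f:V\to\mathbb R$ satisfy $\nabla f\in\ell^p(E)$.

Choose positive $p$-summable lengths $\ell\ge|\nabla f|$. Then $|f(x)-f(y)|\le d_\ell(x,y)$. By the proof of Corollary 2(b), $(*)$ holds, so $f$ has a finite limit at infinity. Subtracting a constant, we may assume that this limit is $0$.

We finish with the standard truncation argument. For $s>0$, the function $f_s=\operatorname{sgn}(f)\max\{|f|-s,0\}$ has finite support, and
$$|\nabla f-\nabla f_s|\le\min\{|\nabla f|,\,2s\}.$$
By dominated convergence, $\nabla f_s\to\nabla f$ in $\ell^p(E)$ as $s\to0$. ∎

## 9. Proof of Theorem 4

The proof adapts the classical symmetrisation proof of Sobolev embeddings. If $I$ is bounded, then $a$ is summable and Theorem 0 applies. So assume $I(n)\to\infty$. By dominated convergence,
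$$\tau_M:=\sum_n\frac{a_n}{I(\max\{n,M\})}\to0\qquad(M\to\infty).$$

Fix $M\ge1$ and vertices $x,y$. Choose paths with $M$ edges starting at $x$ and at $y$, and let $\rho_x,\rho_y$ be their $\ell$-lengths. Let $H$ be a finite subgraph as in the definition of the profile, containing both paths.

Give each edge of $H$ Lebesgue measure $1$. Extend $f=d_\ell(x,\cdot)$ affinely from the vertices to the edges, so that $|f'|\le\ell(e)$ on each edge $e$. Let $\mu(t)$ and $\nu(t)$ be the measures of $\{f<t\}$ and $\{f>t\}$. Let $N(t)$ be the number of points of $H$ where $f=t$. Define the nonincreasing function $w(s)=1/I(\max\{\lceil s\rceil,M\})$.

Suppose that $\rho_x<t<d_\ell(x,y)-\rho_y$, and that $t$ is not the value of $f$ at a vertex of $H$. Then $\mu(t),\nu(t)\ge M$. The vertex set $A=\{v\in V(H):f(v)<t\}$ satisfies
$$|\partial_HA|=N(t),\qquad v_H(A)\ge\lceil\mu(t)\rceil,\qquad v_H(V(H)\setminus A)\ge\lceil\nu(t)\rceil.$$
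The profile inequality therefore gives $1\le N(t)\big(w(\mu(t))+w(\nu(t))\big)$. Integrating over $t$ and changing variables on each edge,
$$d_\ell(x,y)-\rho_x-\rho_y\le\int_H|f'|\,w(\mu(f))+\int_H|f'|\,w(\nu(f)).$$

Let $H'$ be the union of the edges on which $f'\ne0$. Level sets of $f$ in $H'$ have measure zero, so $\{z\in H':\mu(f(z))\le s\}$ has measure at most $s$. Hence the decreasing rearrangement of $\mathbf 1_{H'}\,w(\mu(f))$ is at most $w(s)$ almost everywhere. That of $|f'|$ is at most $a_{\lceil s\rceil}$.

By the Hardy–Littlewood rearrangement inequality, the first integral is at most $\int_0^\infty a_{\lceil s\rceil}w(s)\,ds=\tau_M$. The second is bounded in the same way. Thus
$$d_\ell(x,y)\le\rho_x+\rho_y+2\tau_M.$$
For fixed $M$ we have $\rho_x,\rho_y\to0$ as $x,y\to\infty$, because $G$ is locally finite and $a_n\to0$. Letting $M\to\infty$ gives $(*)$, and Lemma 5 finishes the proof. ∎

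## References

1. A. Georgakopoulos, *Graph topologies induced by edge lengths*, Discrete Math. 311 (2011), 1523–1542.
2. A. Georgakopoulos, S. Haeseler, M. Keller, D. Lenz, R. K. Wojciechowski, *Graphs of finite measure*, arXiv:1309.3501.
3. M. Düfel, J. B. Kennedy, D. Mugnolo, M. Plümer, M. Täufer, *On the spectrum of infinite quantum graphs*, arXiv:2207.04024.
4. M. Keller, D. Lenz, M. Schmidt, R. K. Wojciechowski, *Note on uniformly transient graphs*, arXiv:1412.0815.
5. M. Gromov, *Asymptotic invariants of infinite groups*, in Geometric Group Theory, Vol. 2, Cambridge Univ. Press, 1993.
6. J. Cheeger, M. Gromov, *$L_2$-cohomology and group cohomology*, Topology 25 (1986).
7. R. Tessera, *Vanishing of the first reduced cohomology with values in an $L^p$-representation*, arXiv:math/0611001.
8. A. Gournay, *Boundary values, random walks and $\ell^p$-cohomology in degree one*, arXiv:1303.4091.
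9. A. Gournay, *Cuts, flows and gradient conditions on harmonic functions*, arXiv:2206.13275; *Radial isoperimetry and absence of harmonic functions with $\ell^p$-gradient*, arXiv:2509.22731.
10. D. Osin, K. Toyosawa, Z. Yang, *A paradoxical route from hyperbolic geometry to proper proximality*, arXiv:2609.21896.
11. E. M. Stein, *Editor's note: the differentiability of functions in $\mathbb R^n$*, Ann. of Math. 113 (1981).
12. T. Coulhon, L. Saloff-Coste, *Isopérimétrie pour les groupes et les variétés*, Rev. Mat. Iberoamericana 9 (1993).
13. V. A. Kaimanovich, A. M. Vershik, *Random walks on discrete groups: boundary and entropy*, Ann. Probab. 11 (1983).
14. I. Benjamini, H. Duminil-Copin, G. Kozma, A. Yadin, *Disorder, entropy and harmonic functions*, Ann. Probab. 43 (2015).
15. W. Woess, *Random Walks on Infinite Graphs and Groups*, Cambridge Univ. Press, 2000.
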